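\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\Ra}{\mathcal R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bK}{\mathbf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\abr}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}

\title[Extremizers beyond the endpoint]
{Extremizers Of Radon Transform Inequalities Beyond The Endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $1<p<\frac d{d-1}$ the Radon transform obeys an affine invariant mixed norm
inequality of Oberlin and Stein. We find its optimal constant and all of its
extremizers for every such $p$. Christ did this for $p=\frac{d+1}d$, the endpoint
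of the unmixed inequalities. We also pass the corresponding endpoint for
$k$-plane transforms whose codimension is $2$ or $4$ and divides $d$, and we show that
Christ's constant is the exact norm of a class of curved Radon transforms.
\end{abstract}
\maketitle

\section{Introduction}

Fix a dimension $d\ge2$. For $t\in\R$ and $\theta\in S^{d-1}$, write
$\Ra f(t,\theta)$ for the integral of $f$ over the hyperplane $x\cdot\theta=t$.
We measure it in the norms
\[
\norm{F}_{r,q}=\Big(\tfrac12\int_{S^{d-1}}\norm{F(\cdot,\theta)}_{L^q(\R)}^r\,d\theta\Big)^{1/r}.
\]
Oberlin and Stein \cite{OS} showed that for $p>1$, the Radon transform $\Ra$ is bounded
from $L^p(\R^d)$ to this space exactly when $r\le p'$ and
\begin{equation}\label{range}
1<p<\frac d{d-1},\qquad p'=dq'.
\end{equation}
Primes on exponents denote conjugates. The strongest of these inequalities is
\begin{equation}\label{main}
\norm{\Ra f}_{p',q}\le\bA_p\norm f_p,
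\end{equation}
in which $\bA_p$ stands for the optimal constant. When $p=\frac{d+1}d$ one has
$p'=q=d+1$, and no inequality with $r=q$ exists for larger $p$. At this endpoint,
Christ \cite{Ch} proved that the extremizers are the multiples of the affine images of
$(1+|x|^2)^{-d/2}$. We treat the whole range \eqref{range}. Put
\[
\bK_m(\sigma)=
\frac{\Gamma(\frac{\sigma-d}2)^m\,\Gamma(\frac\sigma2)^{d-m}}{\Gamma(\frac{\sigma-m}2)^d}.
\]

\begin{theorem}\label{thm:main}
For all exponents satisfying \eqref{range}, equality holds in \eqref{main} for
$f(x)=(1+|x|^2)^{-\frac1{2(p-1)}}$, and $\bA_p^{p'}=\frac12|S^{d-1}|\,\bK_1(p')$.
\end{theorem}

\begin{theorem}\label{thm:unique}
For the same exponents, the extremizers of \eqref{main} are precisely the functions
$C(1+|\phi(x)|^2)^{-\frac1{2(p-1)}}$, with $C\in\mathbb C\setminus\{0\}$ and $\phi$ an
affine bijection of $\R^d$.
\end{theorem}

By H\"older's inequality on the sphere, the radial function of Theorem~\ref{thm:main}
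is also extremal for each $r<p'$. Thus every inequality of Oberlin and Stein is obtained
in sharp form. The case $r=q\le d+1$ is the hyperplane case of a conjecture of
Baernstein and Loss \cite{BL}, who proved it for $q=2$, and for integer $q$ when $d=3$;
see \cite{Fl2} for a recent account. Exponents $p>\frac{d+1}d$, for which
$q>d+1$, lie outside that conjecture.

The $k$-plane transform has an endpoint of its own. Let $m=d-k$, let $dE$ be the invariant
probability measure on the $m$-dimensional subspaces $E$ of $\R^d$, and set
$\Ra_kf(E,y)=\int_{E^\perp}f(y+z)\,dz$ for $y\in E$. The unmixed inequalities end at
$p=\frac{d+1}{k+1}$, where Drouot \cite{Dr} found the optimal constant and
Flock \cite{Fl} all extremizers. For $k\ge d/2$, mixed norm inequalities
persist for all $p<d/k$ \cite{Ch84}. The range of $p$ in the next theorem contains
the entire interval $[\frac{d+1}{k+1},\frac dk)$.

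\begin{theorem}\label{thm:kplane}
Suppose that $m\in\{2,4\}$ divides $d$ and that $k=d-m>0$. Let $\frac{d+m}d\le p<\frac dk$,
$\sigma=mp'=dq'$, and $1\le r\le p'$. Then
\[
\Big(\int\norm{\Ra_kf(E,\cdot)}_q^r\,dE\Big)^{1/r}\le\bK_m(\sigma)^{1/\sigma}\norm f_p
\]
for $f\in L^p(\R^d)$, with equality if and only if
$f(x)=C(\delta+|x-x_0|^2)^{-\frac m{2(p-1)}}$ for some $C\in\mathbb C$, $\delta>0$ and $x_0\in\R^d$.
\end{theorem}

For $p\le\frac{d+1}d$, the hyperplanes can be bent without changing the constant.
Call a function $c$ of $(u,a)\in\R^{d-1}\times\R^{d-1}$ \emph{triangular} if
\[
c(u,a)=\sum_{j=1}^{d-1}c_j(u_1,\dots,u_j,a_j,\dots,a_{d-1}),
\]
where $c_j$ is real and $C^2$, and $\partial_{u_j}\partial_{a_j}c_j$ does not change sign. Define
\[
T_cf(a,b)=\int_{\R^{d-1}}f(u,b+c(u,a))\,|\det\partial_u\partial_ac(u,a)|^{1/p'}\,du.
\]

\begin{theorem}\label{thm:curved}
Let $1<p\le\frac{d+1}d$ and $p'=dq'$. If $c$ is triangular and
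$\det\partial_u\partial_ac\not\equiv0$, then $T_c:L^p(\R^d)\to L^{p'}_aL^q_b$ has norm exactly $\bA_p$.
\end{theorem}

For example, let each $\varphi_j\in C^2(\R)$ be convex or concave, and not affine. Take
$c=-\sum\varphi_j(a_j-u_j)$. We find that convolution with affine surface measure on
the hypersurface $x_d=\sum\varphi_j(x_j)$ has norm $\bA_{(d+1)/d}$ from $L^{(d+1)/d}$ to
$L^{d+1}$. The paraboloid is the case treated in \cite{Ch}. No bound is assumed on the number
of points common to $d$ translates of the hypersurface, as it is in Oberlin's
estimates \cite{Ob}.

Two natural statements are not proved here. The first is the inequality of
Theorem~\ref{thm:kplane} for every $k$, every $p<d/k$, and $r=\sigma$; for $k=1$ this would contain the
Kakeya maximal conjecture. The second is the convolution inequality just described for an
arbitrary convex graph, when $d\ge3$.

No prior knowledge of the existence or regularity of extremizers is used. The argument has three parts.
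\newline
(i) For $p\ge\frac{d+1}d$ we apply Busemann's random simplex inequality to the adjoint
operator twice, first with a positive exponent and then with a nonpositive one. Over
$\mathbb C$ and $\mathbb H$ the same reasoning gives Theorem~\ref{thm:kplane}. See
\S\S\ref{s:simplex} and \ref{s:beyond}.
\newline
(ii) For $p\le\frac{d+1}d$ we prove a two-parameter family of sharp planar inequalities, and
write the operator as a product of $d-1$ planar ones. See \S\S\ref{s:planar} and \ref{s:factor}.
\newline
(iii) In either range, equality in Busemann's inequality forces a power of the extremizer
to be a quadratic polynomial. See \S\ref{s:ID}.

\medskip\noindent{\bf Notation:}\ We write $\abr x=(1+|x|^2)^{1/2}$ and, for $t>n$,
\[
I_n(t)=\int_{\R^n}\abr x^{-t}dx=\pi^{n/2}\frac{\Gamma(\frac{t-n}2)}{\Gamma(\frac t2)}
=\prod_{i=0}^{n-1}I(t-i),\qquad I=I_1 .
\]
In $L^r_aL^q_b$ the norm in $b$ is taken first. In a double integral, $\nu_1,\nu_2$ are
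the values of a function $\nu$ at the two variables, and $[\nu]=\nu_1-\nu_2$.
In the proofs, $C$ is a positive constant which may change from line to line.

\section{Identities}\label{s:identities}

Until the end of \S\ref{s:beyond}, $\K$ is one of $\R,\mathbb C,\mathbb H$, its real
dimension is $m$, and $\R^d=\K^N$ with $N\ge2$. We put $k=d-m$ and assume that $p'=Nq'$ with
$1<q<\infty$. Points $x=(u,w)\in\K^{N-1}\times\K$ are columns. Covectors $\xi$ are rows, on
which scalars act from the left. For an $N\times N$ matrix $M$, let $J(M)$ be the absolute value of
the real determinant of $x\mapsto Mx$, or equivalently of $\xi\mapsto\xi M$.
For a row $a\in\K^{N-1}$ set $\xi_a=(-a,1)$. As in \cite{Ch}, we work with
\[
\Ra^\sharp f(a,b)=\int_{\K^{N-1}}f(u,b+au)\,du,
\]
whose adjoint is $\Ra^{\sharp*}g(x)=\int g(a,\xi_ax)\,da$.

\begin{lemma}\label{l:chart}
If $h\ge0$ and $h(t\xi)=|t|^{-d}h(\xi)$ for $t\in\K\setminus\{0\}$, then
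\[
|S^{m-1}|\int h(\xi_a)\,da=d\,|\{h\ge1\}|=\int_{S^{d-1}}h .
\]
Replacing $h(\xi)$ by $h(\xi M)$, with $M$ invertible, divides these quantities by $J(M)$.
\end{lemma}

\begin{proof}
Compute $|\{h\ge1\}|$ in polar coordinates, and again in the coordinates
$\xi=t\xi_a$, for which $d\xi=|t|^{d-m}dt\,da$.
\end{proof}

Let $E_\xi$ be the orthogonal complement of $\{x:\xi x=0\}$.

\begin{lemma}\label{l:affine}
One has
\[
|S^{m-1}|\,\norm{\Ra^\sharp f}_{L^{p'}_aL^q_b}^{p'}
=\int_{S^{d-1}}\norm{\Ra_kf(E_\xi,\cdot)}_q^{p'}\,d\xi .
\]
The ratio $\norm{\Ra^\sharp f}_{L^{p'}_aL^q_b}/\norm f_p$ is unchanged by invertible
substitutions $x\mapsto Mx+x_0$.
\end{lemma}

\begin{proof}
Let $n_f(\xi)$ be the $L^q(\K)$ norm of the density of the image of $f\,dx$ under $x\mapsto\xi x$.
This equals $\norm{\Ra^\sharp f(a,\cdot)}_q$ if $\xi=\xi_a$, and $\norm{\Ra_kf(E_\xi,\cdot)}_q$
if $|\xi|=1$. Since $n_f(t\xi)=|t|^{-m/q'}n_f(\xi)$, Lemma~\ref{l:chart} applies to $n_f^{p'}$.
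Translating $f$ does not affect $n_f$. Also $n_{f\circ M^{-1}}(\xi)=J(M)n_f(\xi M)$, so
passing to $f\circ M^{-1}$ multiplies both norms by $J(M)^{1/p}$.
\end{proof}

In particular, when $\K=\R$ the norm of $\Ra^\sharp$ is $\bA_p$, and \eqref{main} is affine invariant.

Let $\sigma=mp'$ and $f_p(x)=\abr x^{m-\sigma}$. Then
$\Ra_kf_p(E,y)=I_k(\sigma-m)\abr y^{d-\sigma}$. Because $p(\sigma-m)=q(\sigma-d)=\sigma$ and
$I_d(\sigma)=I_m(\sigma)I_k(\sigma-m)$, we obtain, for every $E$,
\begin{equation}\label{value}
\Big(\frac{\norm{\Ra_kf_p(E,\cdot)}_q}{\norm{f_p}_p}\Big)^\sigma
=\frac{I_d(\sigma)^m}{I_m(\sigma)^d}=\bK_m(\sigma).
\end{equation}

\section{Random simplices}\label{s:simplex}

The inequalities of this section go back to Busemann \cite{Bu}. For nonconvex sets see
\cite{Ch84,Pf}, and for complex and quaternionic versions see \cite{SW}. We include a proof
because we need the cases of equality for arbitrary measurable sets.

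Let $D(\xi_1,\dots,\xi_N)$ be $J$ of the matrix with rows $\xi_i$. By Gram--Schmidt,
\begin{equation}\label{GS}
D^{1/m}=\prod_{i=1}^N\operatorname{dist}(\xi_i,\K\xi_1+\dots+\K\xi_{i-1}).
\end{equation}

\begin{lemma}\label{l:sets}
Let $\Omega\subset\K^N$ have finite positive measure, and let $\Omega^*$ be the centered ball
of equal measure. For each $r>0$,
\[
|\Omega^N\cap\{D\le r\}|\le|(\Omega^*)^N\cap\{D\le r\}|.
\]
If equality holds for almost all $r$, then $\Omega=\{\xi:|\xi M|\le1\}$ up to a null set, for some invertible $M$.
\end{lemma}

\begin{proof}
For $h\ge0$ put $L(h)=\int_{D\le r}\prod h(\xi_i)\,d\xi_i$. Write
$\xi_i=(y_i,t_i)\in\K^{N-1}\times\K$. For almost every $(y_i)$ there are nonzero
$\mu_i\in\K$ with $\sum\mu_iy_i=0$, and then $D$ is a constant multiple of $|\sum\mu_it_i|^m$.
The inequality of Brascamp, Lieb and Luttinger \cite{BLL} states, in particular, that
$\int_{(\R^m)^N}h_0(\sum s_i)\prod h_i(s_i)\,ds$ does not decrease when the nonnegative functions
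$h_0,\dots,h_N$ are replaced by their symmetric decreasing rearrangements. Take $s_i=\mu_it_i$.
It follows that $L(h)$ does not decrease when $h$ is rearranged on each translate of the
last coordinate line. As $D$ is invariant under right multiplication by unitary matrices, the same
is true for any line $\K e$.

Let $h$ be Lipschitz and supported in a centered ball. These symmetrizations preserve such
a support condition, do not increase the Lipschitz constant, and are contractions in the uniform norm.
The uniform closure of the set of iterated symmetrals of $h$ is therefore compact and
stable under them. A member $\tilde h$ which minimizes $\int|\xi|^2\tilde h$ is fixed by all
of them, since a symmetrization which alters a function lowers this integral. Thus
$\tilde h$ is nonincreasing on rays. If $|\xi|=|\xi'|$, the line $\K(\xi-\xi')$ shows that
$\tilde h(\xi)=\tilde h(\xi')$. Hence $\tilde h$ is the radial rearrangement $h^*$, and
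$L(h)\le L(h^*)$. Approximation in $L^1$ extends this to $h=\one_\Omega$.

In the case of equality, $D^{2/m}$ has the same finite integral over $\Omega^N$ as over
$(\Omega^*)^N$. By \eqref{GS} and Fubini's theorem, $\int_\Omega|\xi v|^2d\xi<\infty$ for a
spanning set of columns $v$. So the matrix $\int_\Omega\bar\xi^{\,T}\xi\,d\xi$ is finite, and after a
measure preserving substitution $\xi\mapsto\xi M$ it is scalar. Integrating \eqref{GS}
in $\xi_N,\dots,\xi_1$ in turn now gives
\[
\int_{\Omega^N}D^{2/m}=N!\Big(\frac1N\int_\Omega|\xi|^2\Big)^N,
\]
and likewise for $\Omega^*$. Therefore $\int_\Omega|\xi|^2=\int_{\Omega^*}|\xi|^2$, which
forces $\Omega=\Omega^*$ up to a null set.
\end{proof}

For $\lambda>-1$ and $h\ge0$ on $\K^{N-1}$, write $\Delta=D(\xi_{a_1},\dots,\xi_{a_N})$ and
\[
\mathcal B_\lambda(h)=\int\Delta^\lambda\prod_{i=1}^Nh(a_i)\,da_i .
\]

\begin{lemma}\label{l:busemann}
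There are constants $B_\lambda\in(0,\infty)$ such that
\begin{equation}\label{bus}
\mathcal B_\lambda(h)\ge B_\lambda\Big(\int h^{N/(N+\lambda)}\Big)^{N+\lambda}\qquad\text{if }\lambda>0,
\end{equation}
while the opposite inequality holds if $-1<\lambda\le0$. Equality holds for
$h(a)=|\xi_aM|^{-m(N+\lambda)}$ with $M$ invertible. For $\lambda>0$ there is no other case of equality
in which both sides are finite and positive.
\end{lemma}

\begin{proof}
Let $\Omega=\{t\xi_a:|t|^{m(N+\lambda)}\le h(a)\}$. Up to factors independent of $h$,
$|\Omega|$ equals $\int h^{N/(N+\lambda)}$ and $\int_{\Omega^N}D^\lambda$ equals
$\mathcal B_\lambda(h)$. We may assume that $0<|\Omega|<\infty$. Now $D^\lambda$ is the integral of $|\lambda|r^{\lambda-1}$ over
$0<r<D$ if $\lambda>0$, and over $r\ge D$ if $\lambda<0$. So Lemma~\ref{l:sets} applies.
The ratio $|\Omega|^{-N-\lambda}\int_{\Omega^N}D^\lambda$ is invariant under $\xi\mapsto\xi M$,
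and is finite for a ball by \eqref{GS}. The case $\lambda=0$ is an identity.
\end{proof}

\section{Beyond the endpoint}\label{s:beyond}

Say that $g\ge0$ is \emph{ellipsoidal on pencils} if for almost every $x$, the function
$a\mapsto g(a,\xi_ax)$ agrees almost everywhere either with $0$, or with $|\xi_aM_x|^{-d}$ for
some invertible matrix $M_x$.

\begin{proposition}\label{p:beyond}
Let $N<p'\le N+1$. Then $f_p$ is an extremizer for $\Ra^\sharp:L^p\to L^{p'}_aL^q_b$.
Every nonnegative extremizer of the adjoint is ellipsoidal on pencils.
\end{proposition}

\begin{proof}
Put $\lambda=p'-N\in(0,1]$. Let $g\ge0$, $V=\Ra^{\sharp*}g$, and $n(a)=\int g(a,b)^{q'}db$.
Since $q'=(N+\lambda)/N$, inequality \eqref{bus} with $h(a)=g(a,\xi_ax)^{q'}$ reads
\begin{equation}\label{pointwise}
B_\lambda V(x)^{p'}\le\int\Delta^\lambda\prod_{i=1}^Ng(a_i,\xi_{a_i}x)^{q'}\,da_i .
\end{equation}
The map $x\mapsto(\xi_{a_i}x)_{i=1}^N$ has Jacobian $\Delta$. Integrate in $x$, and use
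Lemma~\ref{l:busemann} again, now with the exponent $\lambda-1\in(-1,0]$:
\[
B_\lambda\norm V_{p'}^{p'}\le\mathcal B_{\lambda-1}(n)
\le B_{\lambda-1}\Big(\int n^{N/(p'-1)}\Big)^{p'-1}
=B_{\lambda-1}\norm g_{L^p_aL^{q'}_b}^{p'}.
\]

Consider $g_0=(1+|a|^2+|b|^2)^{-d/2}$. Here $g_0(a,\xi_ax)=|\xi_aM_x|^{-d}$ with
$M_x=(1+x\bar x^{T})^{1/2}$, and $n(a)=C|\xi_a|^{-m(N+\lambda-1)}$. Both inequalities are thus
equalities, so $g_0$ is an extremizer of the adjoint. Since $J(M_x)=\abr x^m$,
Lemma~\ref{l:chart} gives $\Ra^{\sharp*}g_0=C\abr x^{-m}$. By duality
$(\Ra^{\sharp*}g_0)^{p'-1}=Cf_p$ is an extremizer for $\Ra^\sharp$.
Any nonnegative extremizer $g$ gives equality in \eqref{pointwise}, with finite sides, for almost
every $x$. Lemma~\ref{l:busemann} then yields the last assertion.
\end{proof}

With $\K=\R$, this and \eqref{value} prove Theorem~\ref{thm:main} for $p\ge\frac{d+1}d$.
With $\K=\mathbb C$ or $\mathbb H$, apply the proposition to $f\circ O$, where $O\in O(d)$.
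By Lemma~\ref{l:affine} and \eqref{value},
\begin{equation}\label{rotated}
\frac1{|S^{d-1}|}\int_{S^{d-1}}\norm{\Ra_kf(OE_\xi,\cdot)}_q^{p'}\,d\xi
\le\bK_m(\sigma)^{1/m}\norm f_p^{p'}.
\end{equation}
The average over $O$ is the inequality of Theorem~\ref{thm:kplane} for $r=p'$.
H\"older's inequality gives it for smaller $r$.

\section{A planar inequality}\label{s:planar}

If $p'>d+1$, the second application of Lemma~\ref{l:busemann} above goes the wrong way.
The following result replaces it. Let $c\in C^2(\R^2)$ be real, with $c_{ua}=\partial_u\partial_ac$
not changing sign, and set
\[
Xf(a,b)=\int_\R f(u,b+c(u,a))\,|c_{ua}(u,a)|^{1/s}\,du .
\]

\begin{proposition}\label{p:planar}
Let $\alpha\ge2$, let $\gamma=2$ or $\gamma\ge3$, and let $s=\alpha+\gamma-1$. Then
\begin{equation}\label{planar}
\norm{Xf}^s_{L^s_aL^{s/(\alpha-1)}_b}\le\frac{I(\alpha)I(\gamma)}{I(s)}\,
\norm f^s_{L^{s'}_uL^{s/\alpha}_w}.
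\end{equation}
If $\gamma=2$, $\alpha>2$ and $c=ua$, then every $g\ge0$ of finite norm which gives equality in the dual
inequality is ellipsoidal on pencils.
\end{proposition}

Replacing $a$ by $-a$ if necessary, we assume that $c_{ua}\ge0$. Both cases use monotone
transport to the expected extremizer, in the spirit of Barthe \cite{Ba}.

\begin{proof}[Proof for $\gamma=2$]
Put $\lambda=\alpha-1\ge1$, so that $s=\lambda+2$. A function $g\ge0$ of norm one in $L^{s'}_aL^{s/2}_b$ can be written
\[
g(a,b)^s=\varphi(a)^{s-1}\rho(a,b)^2,
\]
where $\varphi$ and each $\rho(a,\cdot)$ are probability densities. We must bound the $L^s$ norm of
$V(u,w)=\int g(a,w-c(u,a))\,c_{ua}^{1/s}\,da$.

Let $\vartheta(a)=\pi\int_{-\infty}^a\varphi$. On the interval $U$ where $0<\vartheta<\pi$, put
$v=-\cot\vartheta$, so that $v'=\pi\varphi\abr v^2$. Fix $(u,w)$, and define functions of $a\in U$ by
\[
\eta=c_u(u,a),\qquad \nu=\rho(a,w-c(u,a))\,\varphi\,\abr v^{1-\lambda},\qquad
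z'=(\eta')^{1/\lambda}(v')^{1-1/\lambda}.
\]
H\"older's inequality gives $|[z]|^\lambda\le|[\eta]|\,|[v]|^{\lambda-1}$. Moreover
$\nu^2(z')^\lambda=\pi^{\lambda-1}g^sc_{ua}$, with $g$ evaluated at $(a,w-c(u,a))$.
Define $h$ by $h(z(a))=\nu(a)/z'(a)$ where $z'(a)>0$, and $h=0$ elsewhere. Then
$\int h^{2/s}dz=\pi^{(\lambda-1)/s}V(u,w)$.

For $\K=\R$ and $N=2$, the case of equality $h=\abr z^{-s}$ in \eqref{bus} and the formula
$\int_0^\pi\sin^\lambda=I(\lambda+2)$ show that $B_\lambda=\pi^{-\lambda-1}I(s)$. Hence
\begin{equation}\label{pencil}
\pi^{-2}I(s)V(u,w)^s\le\mathcal B_\lambda(h)
\le\iint\nu_1\nu_2\,|[\eta]|\,|[v]|^{\lambda-1}\,da_1\,da_2 .
\end{equation}
For fixed $a_1,a_2$, the function $u\mapsto c(u,a_1)-c(u,a_2)$ is monotone with derivative $[\eta]$, so
\[
\iint\rho(a_1,w-c(u,a_1))\,\rho(a_2,w-c(u,a_2))\,|[\eta]|\,du\,dw\le1 .
\]
Also $|[v]|=\abr{v_1}\abr{v_2}|\sin[\vartheta]|$. The integral of the right side of
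\eqref{pencil} over $(u,w)$ is therefore at most
$\iint\varphi_1\varphi_2|\sin[\vartheta]|^{\lambda-1}=I(\alpha)/\pi$.
Since $I(2)=\pi$, this is the dual of \eqref{planar}.

Suppose that equality holds, with $c=ua$ and $\lambda>1$. For almost every $(u,w)$ the three
members of \eqref{pencil} are then finite and equal. If $V(u,w)=0$, then $g(a,w-ua)=0$ for almost every $a$. Otherwise
Lemma~\ref{l:busemann} gives $h=Q^{-s/2}$, with $Q$ a positive polynomial of degree two. In
particular $z(U)=\R$, and $\nu$ has mass arbitrarily near both ends of $U$. Equality in
H\"older's inequality, with $\eta'=1$, makes $v'$ constant on $U$. So $z$ is affine, $U=\R$, and
$g(a,w-ua)=CQ(z(a))^{-1}$, as claimed.
\end{proof}

\begin{proof}[Proof for $\gamma\ge3$]
By density and Fatou's lemma we may take $f=\chi+\delta\one_{|u|\le R}\abr w^{-\alpha}$, where
$\delta>0$ and $\chi\ge0$ is continuous with compact support in $\{|u|\le R\}$. Normalize $f$ and write
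\[
f(u,w)^s=\varphi(u)^{s-1}\rho(u,w)^\alpha .
\]
Here $\varphi$ and each $\rho(u,\cdot)$ are probability densities, and $\varphi,\rho$ are positive and continuous
for $|u|\le R$. All integrals in $u$ are over $(-R,R)$. Define increasing bijections $v(u)$ and
$w\mapsto\tau(u,w)$ onto $\R$ by
\[
\abr v^{-\alpha}v'=I(\alpha)\varphi,\qquad\abr\tau^{-s}\partial_w\tau=I(s)\rho .
\]
Let $\Psi(\tau)=\int_0^\tau\abr t^{-\alpha-2}dt$ and $e(u)=(1,v)/\abr v$.
From now on $f,\rho,\tau$ are evaluated at $(u,b+c(u,a))$. Define functions of $(a,b)$ by
\[
\Theta=(\Theta_1,\Theta_2)=\int e\,\Psi(\tau)\,\varphi\,du,\qquad
\Lambda=\int\abr\tau^{-\alpha}\varphi\,du .
\]
We shall bound $Xf$ pointwise in terms of $\Theta$ and its derivatives, and then change variables.

\emph{The derivatives of $\Theta$.} For fixed $(a,b)$ put
\[
\eta(u)=c_a(u,a),\qquad \nu(u)=I(s)\,\rho\,\varphi\,\abr\tau^{\gamma-3}\abr v^{-1}.
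\]
The map $\Theta$ is $C^1$, with $\partial_b\Theta=\int(1,v)\nu\,du$ and
$\partial_a\Theta=\int(1,v)\eta\nu\,du$. Thus $P:=\partial_b\Theta_1=\int\nu>0$, and $(a,\Theta_1)$
can serve as coordinates. The range of $\Theta_1$ is the same interval for each $a$.
The derivative of $\Theta_2$ with respect to $a$, with $\Theta_1$ held fixed, is
\[
S=\frac1{2P}\iint\nu_1\nu_2\,[\eta]\,[v]\,du_1\,du_2\ge0 .
\]

\emph{The pointwise bound.} Let $z'=(\eta'v')^{1/2}$. Then $[z]^2\le[\eta][v]$, so if the
primitive $z$ is chosen with $\int z\nu=0$, we have $\int z^2\nu\le S$. Put
$G=(\nu^\alpha\eta'v')^{1/(\alpha+2)}$. As in the usual proof of Carlson's inequality, H\"older's
inequality gives, for each $\kappa>0$,
\begin{align*}
\Big(\int G\Big)^{\alpha+2}
&\le\Big(\int\nu\abr{\kappa z}^2\Big)^\alpha\Big(\int\abr{\kappa z}^{-\alpha}z'\Big)^2\\
&\le(P+\kappa^2S)^\alpha\kappa^{-2}I(\alpha)^2 .
\end{align*}
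The infimum over $\kappa$ is $\omega I(\alpha)^2P^{\alpha-1}S$, where
$\omega=\alpha^\alpha(\alpha-1)^{1-\alpha}$. The definitions give
\[
f^sc_{ua}=I(\alpha)^{-1}I(s)^{-\alpha}\,G^{\alpha+2}\,(\abr\tau^{-\alpha}\varphi)^{\gamma-3}.
\]
Since $(\alpha+2)+(\gamma-3)=s$, another application of H\"older's inequality yields
\begin{equation}\label{linebound}
(Xf)^s\le\omega I(\alpha)I(s)^{-\alpha}P^{\alpha-1}S\,\Lambda^{\gamma-3}.
\end{equation}

\emph{A bound for $\Lambda$.} For $Y\in\R^2$ let $\Theta^0(Y)$ and $\Lambda^0(Y)$ be the
integrals defining $\Theta$ and $\Lambda$, with $\tau$ replaced by $Y\cdot e$. Then $\Theta^0$ is
the gradient of a strictly convex function $W$. For $Y\ne0$,
\[
\lim_{t\to+\infty}W(tY)/t=\Psi(\infty)\int|Y\cdot e|\varphi\,du>Y\cdot\Theta(a,b).
\]
So $W(Y)-Y\cdot\Theta(a,b)$ has a minimum, and $\Theta(a,b)=\Theta^0(Y)$ for exactly one $Y$.
For fixed $t$, the function $\tau\mapsto\abr\tau^{-\alpha}+\alpha t\Psi(\tau)$ has derivative
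$\alpha(t-\tau)\Psi'(\tau)$, and is therefore largest at $\tau=t$. Take $t=Y\cdot e$ and integrate
against $\varphi$. The terms containing $\Psi$ cancel, leaving $\Lambda\le\Lambda^0(Y)$.
Hence $\Lambda^{\gamma-3}\le H(\Theta)$, where $H(\Theta^0(Y))=\Lambda^0(Y)^{\gamma-3}$ and $H=0$ off the
range of $\Theta^0$.

\emph{Integration.} We have $P\,db=d\Theta_1$. By \eqref{linebound} and Minkowski's inequality,
which applies because $\alpha-1\ge1$, the left side of \eqref{planar} is at most
$\omega I(\alpha)I(s)^{-\alpha}$ times
\begin{equation}\label{mink}
\int\Big(\int(HS)^{\frac1{\alpha-1}}d\Theta_1\Big)^{\alpha-1}da
\le\Big(\int\Big(\int H\,d\Theta_2\Big)^{\frac1{\alpha-1}}d\Theta_1\Big)^{\alpha-1}.
\end{equation}
To evaluate the right side, substitute $\Theta=\Theta^0(Y)$ with $Y=(t\abr y,y)$, and use $v$ as
the variable in the integrals defining $\Theta^0$ and $\Lambda^0$. For some $v_0$,
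\[
Z(v):=1+v^2+(Y_1+Y_2v)^2=\abr t^2+\abr y^2(v-v_0)^2 .
\]
Therefore $\Lambda^0=I(\alpha)^{-1}\int Z^{-\alpha/2}dv=\abr y^{-1}\abr t^{1-\alpha}$. The derivative of
$\Theta^0$ with respect to $Y$ is $\int(1,v)\otimes(1,v)\,\nu^0\,dv$, where $\nu^0=I(\alpha)^{-1}Z^{-(\alpha+2)/2}$.
This density has mass $\frac{\alpha-1}\alpha\abr y^{-1}\abr t^{-\alpha-1}$ and, when normalized,
variance $\frac1{\alpha-1}\abr t^2\abr y^{-2}$. By oddness, $\Theta^0_1=0$ when $t=0$. Consequently
$\Theta_1^0$ depends only on $t$, and
\[
d\Theta_1=\tfrac{\alpha-1}\alpha\abr t^{-\alpha-1}dt,\qquad
d\Theta_2=\tfrac1\alpha\abr t^{1-\alpha}\abr y^{-3}dy\quad(t\text{ fixed}).
\]
It follows that $\int H\,d\Theta_2=\alpha^{-1}I(\gamma)\abr t^{(1-\alpha)(\gamma-2)}$, and that the
right side of \eqref{mink} equals $\omega^{-1}I(\gamma)I(s)^{\alpha-1}$. This proves \eqref{planar}.
\end{proof}

\section{Factorization}\label{s:factor}

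Here $\K=\R$ and $s=p'\ge d+1$. Put $\beta=s-d\ge1$, so that $q=s/\beta$. We combine planar
inequalities by means of Minkowski's inequality, as Beckner did for the Fourier transform \cite{Be}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:curved}]
If $c$ is triangular, then so is the matrix $\partial_u\partial_ac$, with diagonal entries
$\partial_{u_j}\partial_{a_j}c_j$. Hence $T_c=X_1X_2\cdots X_{d-1}$, where $X_j$ is the operator of
\S\ref{s:planar} associated to $c_j$. It acts on $(u_j,w)$, and the variables
$u_{<j}$ and $a_{>j}$ are parameters. For $f\ge0$ and $0\le j\le d-1$ let
\[
F_j=X_{j+1}\cdots X_{d-1}f,\qquad
\Phi_j=\norm{F_j}_{L^s_{a_{>j}}L^p_{u_{\le j}}L^{s/(\beta+j)}_w}.
\]
Then $\Phi_{d-1}=\norm f_p$ and $\Phi_0=\norm{T_cf}_{L^{p'}_aL^q_b}$.

Since $s\ge p$, moving the norm $L^s_{a_j}$ inside $L^p_{u_{<j}}$ can only increase $\Phi_{j-1}$.
After this exchange, Proposition~\ref{p:planar} applies for each value of the parameters, with
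$\alpha=\beta+j$ and $\gamma=d-j+1$. It gives
\begin{equation}\label{step}
\Phi_{j-1}^s\le\frac{I(\beta+j)\,I(d-j+1)}{I(s)}\,\Phi_j^s .
\end{equation}
The product of these $d-1$ constants is
\[
I_{d-1}(d)\,\frac{I_d(s)}{I(s)^d}=\tfrac12|S^{d-1}|\,\bK_1(p').
\]
For $c=u\cdot a$ we have $T_c=\Ra^\sharp$, and \eqref{value} shows that $f_p$ attains this
bound. That completes the proof of Theorem~\ref{thm:main}, and shows that $\norm{T_c}\le\bA_p$ in general.

For the opposite inequality, translate so that $\det\partial_u\partial_ac(0,0)\ne0$, and set
\[
c^\varepsilon(u,a)=\varepsilon^{-2}\big(c(\varepsilon u,\varepsilon a)-c(\varepsilon u,0)-c(0,\varepsilon a)+c(0,0)\big).
\]
Terms depending on $u$ alone or on $a$ alone are absorbed by shears in $w$ or in $b$.
Dilating $u,a$ by $\varepsilon$ and $w,b$ by $\varepsilon^2$ preserves the ratio of norms, because $p'=dq'$.
So $\norm{T_{c^\varepsilon}}=\norm{T_c}$. As $\varepsilon\to0$, $c^\varepsilon$ converges in
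$C^2_{\rm loc}$ to a nondegenerate bilinear form $c^0$, and a linear substitution in $u$ shows that
$\norm{T_{c^0}}=\bA_p$. Fatou's lemma, applied to continuous $f\ge0$, gives $\bA_p\le\norm{T_c}$.
\end{proof}

\section{Identification of extremizers}\label{s:ID}

In this section, a negative power of a nonnegative function is taken to be $0$ where the function
vanishes, and \emph{quadratic} means equal almost everywhere to a real polynomial of degree at most two.

\begin{lemma}\label{l:lines}
A measurable function on $\R^d$ which is quadratic on almost every line is quadratic.
\end{lemma}

\begin{proof}
Choose a basis such that the hypothesis holds on almost every line parallel to a basis vector.
Lagrange interpolation at three generic nodes, in one coordinate after another, shows that the
function is a polynomial. If its degree exceeded two, its leading homogeneous part would vanish
in almost every direction.
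\end{proof}

For the next lemma we return to the setting of \S\ref{s:identities}.

\begin{lemma}\label{l:pencils}
If $0\ne g\in L^p_aL^{q'}_b$ is ellipsoidal on pencils, then
$\Ra^{\sharp*}g(x)=C\abr{M'(x-x_0)}^{-m}$ for some $x_0$ and some invertible matrix $M'$ over $\K$.
\end{lemma}

\begin{proof}
The function $Q=g^{-2/d}$ is quadratic on almost every set $\{(a,b):b=\xi_ax\}$. The map
$(x,a_0,a_1)\mapsto(a_0,\xi_{a_0}x,a_1,\xi_{a_1}x)$ is a surjective submersion on $\{a_0\ne a_1\}$.
So $Q$ is quadratic on almost every line, and hence is quadratic. Its homogeneous part of degree two is invariant under left
multiplication by unit scalars, because this is so on almost every subspace $b=-au$.

Since $g(a,\cdot)\in L^{q'}$, the coefficient $\kappa$ of $|b|^2$ in $Q$ is positive. Completing the
square gives
\[
Q=\kappa|b-\xi_ax_0|^2+Q_1(a),
\]
where $Q_1\ge0$ is quadratic and has the same invariance. Now
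$\norm{g(a,\cdot)}_{q'}^p=CQ_1(a)^{-d/2}$ is integrable on $\R^{d-m}$. So $Q_1$ has no zero and its leading part is
definite; that is, $Q_1=|\xi_aM|^2$ with $M$ invertible. Put $y=\sqrt\kappa\,M^{-1}(x-x_0)$. Then
$Q(a,\xi_ax)=|\xi_aM(1+y\bar y^{T})^{1/2}|^2$, and Lemma~\ref{l:chart} gives $\Ra^{\sharp*}g(x)=C\abr y^{-m}$.
\end{proof}

Suppose that $f\ge0$ is an extremizer for $\Ra^\sharp$. Choose $g\ge0$ of norm one with
$\int g\,\Ra^\sharp f=\norm{\Ra^\sharp f}_{L^{p'}_aL^q_b}$. Then $g$ is an extremizer of the adjoint, and
equality in H\"older's inequality gives $f=C(\Ra^{\sharp*}g)^{p'-1}$.
Propositions~\ref{p:beyond} and \ref{p:planar} and Lemma~\ref{l:pencils} therefore show that
\begin{equation}\label{form}
f(x)=Cf_p(M'(x-x_0))
\end{equation}
whenever $N<p'\le N+1$, and also whenever $\K=\R$, $d=2$ and $p'>3$.

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
The functions listed are extremizers by Theorem~\ref{thm:main} and Lemma~\ref{l:affine}.
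Conversely, let $f\ge0$ be an extremizer. In view of \eqref{form}, we may assume that $d\ge3$ and
$p'>d+1$. Equality holds in each inequality \eqref{step}. For $j=d-1$, the planar inequality used there is
\eqref{main} in dimension two, with the same $p$. So for almost every $(u_1,\dots,u_{d-2})$, the
restriction of $f$ to the corresponding plane is zero or is a planar extremizer. By \eqref{form},
$f^{-2(p-1)}$ is quadratic on almost every line parallel to the last axis. Rotations of $f$ are
extremizers too, so the same holds in each direction, and $f^{-2(p-1)}$ is quadratic by
Lemma~\ref{l:lines}. Its power $-p'/2$ is integrable and $p'>d$. Hence it has no zero and its leading
part is definite, and $f$ has the stated form.

If $f$ is a complex extremizer, then $|f|$ is an extremizer, and so is positive almost everywhere. Moreover
$|\Ra f|=\Ra|f|$ almost everywhere. The phase of $f$ is thus constant on almost every hyperplane.
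It therefore takes the same value at almost every pair of points, and is constant.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:kplane}]
The functions listed give equality by \eqref{value} and invariance under translations and dilations.
Conversely, let $f\ge0$ be nonzero and give equality. Then it gives equality for $r=p'$, and
hence in \eqref{rotated} for almost every $O$. So $f\circ O$ has the form \eqref{form} for almost every $O$.
Thus $f^{-2(p-1)/m}$ is a positive quadratic polynomial, whose leading part is definite and is invariant under
almost every orthogonal complex structure on $\R^d$. By continuity it is invariant under all of them.
Given orthonormal vectors $e,e'$, one of these structures maps $e$ to $e'$. The leading part is
therefore a multiple of $|x|^2$. Complex $f$ are handled as in the preceding proof.
\end{proof}

\end{document}
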